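\documentclass[aps,pra,twocolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb}

\def\qed{\hfill$\Box$\medskip}
\def\pf{\noindent{\bf Proof:} }
\def\X{{\cal X}}
\def\Y{{\cal Y}}
\def\Tr{{\rm Tr}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{On the Size of Shares in Quantum Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gottesman proved that every monotone access structure obeying the
no-cloning theorem has a quantum secret sharing scheme. The best
general bound on the size of such a scheme for $n$ parties has been
$2^{n/2+o(n)}$ qubits. I show that almost every such access structure
has a perfect scheme with only polynomially many qubits, and that every
one has a perfect scheme with at most $2^{0.491n}$ qubits when $n$ is
large. Stabilizer schemes can meet neither bound. Both results use a
conversion which shares a qubit at $O(n)$ times the cost of sharing a
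classical bit, for any access structure allowed by no-cloning. The
exponent $0.491$ also holds for purely classical schemes, where it
improves on Nir's $0.496$.
\end{abstract}

\maketitle

\section{Introduction}

A secret sharing scheme hands one share to each of $n$ parties. Some
sets of parties, the {\em authorized} ones, can rebuild the secret from
their shares, and all other sets learn nothing. The family of
authorized sets is the {\em access structure}. When authorization
depends only on the size of a set, the shares can be
short~\cite{Shamir}. Every other monotone rule can be realized
too~\cite{ISN}, but the general constructions use exponentially long
shares.

The secret can also be a quantum state~\cite{CGL}. Two disjoint sets
cannot then both be authorized, since they would clone the state.
Gottesman~\cite{Got} and Smith~\cite{Smith} showed that nothing else
stands in the way. Gottesman's construction is recursive, and he
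remarked that its shares must be much larger than necessary. This paper
is about how small they can be made.

For classical secrets there has been steady progress. The exponent $c$
in the general bound $2^{cn+o(n)}$ was brought below $1$ by Liu and
Vaikuntanathan~\cite{LV}, and later to $0.637$~\cite{ABNP} and
$0.585$~\cite{AN}. In August 2026 Nir~\cite{Nir} reached $1/2$ with a
linear scheme, which is optimal among linear schemes, and $0.496$ with a
nonlinear one. Beimel and Farr\`as~\cite{BF} showed that almost all
access structures need only $2^{\tilde O(\sqrt n)}$ bits.

Only part of this has carried over to quantum secrets. Smith's
construction converts linear schemes, so together with Nir's it gives
$2^{n/2+o(n)}$ qubits. To my knowledge this is the best earlier bound,
both for all quantum access structures and for almost all of them.
\c{C}akan, Goyal, Liu-Zhang, and Ribeiro~\cite{CGLR} can convert a
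nonlinear scheme, but they need a small quantum erasure code from which
every authorized set can decode. They supply one when every authorized
set is a majority, and in some related cases. The known lower bounds
are polynomial~\cite{Got,Sarvepalli}.

In section~\ref{sec:convert} I remove the need for a separate erasure
code: any scheme for a classical bit gives one for a qubit, at a cost of
a factor $O(n)$. In section~\ref{sec:general} I lower the general
exponent to $0.491$, for classical and quantum secrets alike. The
largest gain is in section~\ref{sec:typical}, where I show that almost
every access structure has a scheme of polynomial size, provided the
shares may be quantum. This holds for quantum secrets too.

The polynomial bound rests on a way of sharing classical secrets with
quantum states, developed in section~\ref{sec:classical}. Its starting
point is the recent signed-cycle protocol for two-party conditional
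disclosure of secrets, which was produced by an AI system prompted by
Yuen and written up by May~\cite{May}. May applied it to
forbidden-graph access structures, allowing small errors in both
recovery and privacy. I need a version for $n$ parties with no error.

All the final schemes in this paper are perfect, as in~\cite{Got}. I
count only the size of the shares, and make no claim that encoding or
decoding is fast. The bound for the worst access structure remains
exponential.

\section{Quantum Secrets from Classical Keys}
\label{sec:convert}

The parties are $[n]=\{1,\ldots,n\}$, and I identify a set of parties
with its indicator string. An access structure $\Gamma$ is a family of
subsets of $[n]$ that is closed under taking supersets, contains $[n]$,
and does not contain $\emptyset$. It is a {\em quantum} access structure
if no two of its members are disjoint. A statement holds for {\em almost
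all} structures of either kind if the fraction of that kind for which it
fails tends to $0$ as $n$ grows.

The {\em size} of a scheme is the total number of qubits in the shares,
with a classical bit counted as a qubit. Let $Q(\Gamma)$ be the least
size of a perfect scheme for one qubit. Let $C(\Gamma)$ be the least
size of a perfect scheme for one classical bit, with quantum shares
allowed. A longer secret can be shared one bit or qubit at a time.
Logarithms are in base 2.

The following fact is from~\cite{CGL}; see also Theorem~1 of~\cite{Got}.

\begin{thm}
\label{thm:erasure}
Let an isometry encode a quantum system into two registers. Some channel
on the first register undoes the encoding exactly if and only if the
state of the second register does not depend on the input.
\end{thm}

Encoding followed by recovery is the identity channel, so it also
preserves any entanglement of the input with other systems.

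\begin{thm}
\label{thm:convert}
For every quantum access structure $\Gamma$ on $n$ parties,
\begin{equation}
C(\Gamma)\le Q(\Gamma)\le(4n+2)\,C(\Gamma)+2n .
\end{equation}
\end{thm}

Encrypting a state and sharing the key is an old idea~\cite{NMI,CGLR}.
Purifying such an encryption was used in~\cite{ABMSV} to route a qubit
to one of two places. The remaining difficulty is to bring the qubit
within reach of every authorized set without copying it. I do this by
encrypting repeatedly, and giving each purification to a different
party.

\medskip
\pf For the first inequality, share $|0\rangle$ or $|1\rangle$.

For the second, write $C=C(\Gamma)$. Choose a random two-bit key $k$,
apply the corresponding Pauli operator $P_k$ to the input qubit, and
share the two bits of $k$ independently. If $\sigma_k$ is the state of
the key shares, this is the channel
\begin{equation}
\rho\mapsto\frac14\sum_k P_k\rho P_k^\dagger\otimes\sigma_k .
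\end{equation}
It takes one qubit to $2C+1$ qubits, so it has at most $2^{2C+2}$ Kraus
operators. It therefore extends to an isometry with an extra output $F$
of $2C+2$ qubits. Call this isometry a {\em stage}, and call the
encrypted qubit its {\em ciphertext}. A stage has three properties.

(a) An authorized set holding its key shares and the ciphertext can
recover the input, by reading $k$ and undoing $P_k$.

(b) For an unauthorized set, the joint state of its key shares and the
ciphertext does not depend on the input. Indeed, its part of $\sigma_k$
does not depend on $k$, and $\frac14\sum_kP_k\rho P_k^\dagger=I/2$.

(c) An authorized set $x$ holding its key shares and $F$ can recover the
input. The outputs it lacks are the ciphertext and the key shares of
$[n]\setminus x$. That set is unauthorized, so this follows from (b) and
theorem~\ref{thm:erasure}.

Now run stages $0,1,\ldots,n$. Stage $0$ acts on the secret, and each
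later stage acts on the previous ciphertext. Hand out the key shares of
every stage. For $j\ge1$, give the register $F$ of stage $j$ to party
$j$. Discard the register $F$ of stage $0$ and the last ciphertext. The
size is $(n+1)2C+n(2C+2)$.

Let $x$ be authorized, and pick $j\in x$. By (c), $x$ recovers the input
of stage $j$, using only outputs of that stage. This input is the
ciphertext of stage $j-1$. By (a), $x$ then undoes stages $j-1,\ldots,0$
in turn.

Everything an unauthorized set holds is obtained by a fixed channel from
its key shares in stage $0$ and the ciphertext of stage $0$. By (b), it
learns nothing. \qed

For instance, let the minimal authorized sets be $ABC$, $AD$, $BD$, and
$CD$. The set $BD$ takes the qubit out of $B$'s stage, using $B$'s
purifying register. It then removes the encryptions made in $A$'s stage
and in stage $0$. It never needs $A$'s purifying register.

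The freedom to start from any key scheme matters, because stabilizer
codes cannot do better than the exponent $1/2$. Call a scheme a {\em
stabilizer scheme} if encoding half of a Bell pair gives the normalized
projector onto a qubit stabilizer code. This covers any Clifford
encoding with stabilizer ancillas, followed by discarding qubits. The
usual counting argument for linear schemes~\cite{BGW} applies.

\begin{thm}
\label{thm:stabilizer}
For almost all quantum access structures, every stabilizer scheme has
size $\Omega(2^{n/2}/n^{1/4})$.
\end{thm}

\pf A stabilizer scheme of size $N$ is specified by $N+1$ signed Pauli
operators on $N+1$ qubits and an owner for each share qubit. So there
are $2^{O(N^2+N\log n)}$ schemes of size at most $N$, and each realizes
at most one access structure. On the other hand, we get a quantum access
structure by authorizing any family of sets of size $\lfloor
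n/2\rfloor+1$ together with all larger sets. This gives
$2^{\Omega(2^n/\sqrt n)}$ different structures. \qed

\section{Construction of a General Access Structure}
\label{sec:general}

\begin{thm}
\label{thm:general}
For all sufficiently large $n$, every access structure on $n$ parties
has a perfect, purely classical scheme for one bit of size at most
$2^{0.491n}$. Every quantum access structure has $Q(\Gamma)\le
2^{0.491n}$.
\end{thm}

The plan of combining a linear construction with a nonlinear one is
Nir's~\cite{Nir}. He tailors the linear part to the size of the minimal
authorized sets. The gain here comes from tracking the sizes of the
authorized and unauthorized sets together.

It helps to break the problem into pieces. A {\em task} is a pair
$(\X,\Y)$ of families of sets, with no $x\in\X$ contained in any
$y\in\Y$. A scheme for the task lets each $x\in\X$ recover a bit $s$ and
tells each $y\in\Y$ nothing. To realize $\Gamma$, it is enough to take
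for $\X$ the minimal authorized sets and for $\Y$ the maximal
unauthorized sets. A {\em subtask} is a pair $(\X',\Y')$ with
$\X'\subseteq\X$ and $\Y'\subseteq\Y$, and it {\em covers} the pairs in
$\X'\times\Y'$. Subtasks which cover nothing will be dropped.

The next lemma is a form of the known link between rectangles and
monotone span programs~\cite{Razborov,Gal}.

\begin{lem}
\label{lem:odd}
Suppose a list of subtasks $(\X_r,\Y_r)$ covers every pair in
$\X\times\Y$ an odd number of times. Given a scheme for each subtask,
there is a scheme for $(\X,\Y)$ whose size is the sum of their sizes. It
is classical if they all are.
\end{lem}

\pf Choose bits $t_y$, for $y\in\Y$, at random subject to $\sum_yt_y=s$
modulo 2. Independently for each $r$, share $s_r=\sum_{y\in\Y_r}t_y$
with the $r$th scheme. A set $x\in\X$ recovers $s_r$ whenever
$x\in\X_r$. Each $t_y$ occurs in an odd number of these bits, so their
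sum is $s$.

Fix $y\in\Y$. Flipping $t_y$ is a bijection from the choices for $s=0$
to those for $s=1$. It changes $s_r$ only when $y\in\Y_r$, and in that
case the state of $y$ in the $r$th scheme does not depend on $s_r$. So
$y$ learns nothing. \qed

In particular, we may {\em split} a task according to any label of $x$,
or any label of $y$, and add up the sizes for the pieces.

I also need conditional disclosure of secrets~\cite{GIKM}, in the
following form. A {\em selector scheme} for a function
$g:\{0,1\}^n\to\{0,1\}$ encodes a bit $s$ into a register $W$ and $2n$
classical messages $m_{i,c}$, where $i\in[n]$ and $c\in\{0,1\}$. The
{\em view} at $v\in\{0,1\}^n$ consists of $W$ and
$m_{1,v_1},\ldots,m_{n,v_n}$. The view must determine $s$ when $g(v)=1$,
and must be independent of $s$ when $g(v)=0$. The size counts $W$ and
all $2n$ messages. Liu, Vaikuntanathan, and Wee~\cite{LVW} proved that
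every $g$ has a perfect selector scheme of size $2^{O(\sqrt n\log n)}$
in which $W$ is classical.

Now fix $\Gamma$. Let $k=\lceil\sqrt n\,\rceil$, and divide the parties
into $k$ nonempty blocks $B_1,\ldots,B_k$ of size at most $k$. Split the
task for $\Gamma$ by the numbers $a_j=|x\cap B_j|$ and $b_j=|y\cap
B_j|$. This makes at most $(k+1)^{2k}=2^{o(n)}$ pieces. If $a_j>b_j$ for
some $j$, Shamir's scheme with threshold $a_j$ on $B_j$ solves the piece
with polynomial size. So consider a piece with $a_j\le b_j$ for all $j$,
and put
\begin{equation}
a=\sum_ja_j,\quad b=\sum_jb_j,\quad d=b-a,\quad\delta=d/n .
\end{equation}
I will give one construction which is good for large $\delta$ and one
which is good for small $\delta$. Write $h$ for the binary entropy.

\begin{lem}
\label{lem:far}
The piece has a classical scheme of size
$2^{(n/2)h((1-\delta)/2)+o(n)}$.
\end{lem}

The division into two halves used below reproduces Nir's bound
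$2^{n/2+o(n)}$, and should be credited to him.

\medskip
\pf Divide the blocks into two groups, with unions $L$ and $R$. I sort
the pairs $(x,y)$ by whether the hybrid set $(x\cap L)\cup(y\cap R)$ is
authorized.

For each value $u$ of $x\cap L$, take the subtask
\begin{equation}
\{x:x\cap L=u\},\qquad\{y:u\cup(y\cap R)\in\Gamma\}.
\end{equation}
No such $y$ contains $u$, or it would contain an authorized set. So we
solve this subtask by giving the members of $u$ random bits whose sum is
the secret.

For each value $w$ of $y\cap R$, take the subtask
\begin{equation}
\{x:(x\cap L)\cup w\notin\Gamma\},\qquad\{y:y\cap R=w\}.
\end{equation}
Every such $x$ meets $R\setminus w$, or it would lie inside an
unauthorized set. So we solve this subtask by giving the secret to every
member of $R\setminus w$.

Each pair is covered exactly once. Let $A_j=\log\binom{|B_j|}{a_j}$ and
$A'_j=\log\binom{|B_j|}{b_j}$. By lemma~\ref{lem:odd}, the size is at
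most
\begin{equation}
n\left(2^{\sum_{B_j\subseteq L}A_j}+2^{\sum_{B_j\subseteq R}A'_j}\right).
\label{eq:halves}
\end{equation}
Put $A=\sum_jA_j$ and $A'=\sum_jA'_j$. We may assume $A+A'>0$. Place
each block in $L$ independently with probability $A'/(A+A')$. Both
exponents in (\ref{eq:halves}) then have mean $AA'/(A+A')\le(A+A')/4$
and variance at most $k^3/4$. By Chebyshev's inequality, some choice
makes both at most $(A+A')/4+k^{3/2}$. Finally, by concavity,
\begin{equation}
A+A'\le nh\!\left(\frac an\right)+nh\!\left(1-\frac bn\right)
\le2nh\!\left(\frac{1-\delta}2\right).
\end{equation}
\qed

For instance, take the minimal authorized sets $ABC$ and $AD$, with
$L=\{A,B\}$ and $R=\{C,D\}$. Write $s=t_{AB}+t_{AC}+t_{BCD}$, with one
bit for each maximal unauthorized set. The construction splits
$t_{AC}+t_{BCD}$ between $A$ and $B$, gives $t_{BCD}$ to $A$, gives
$t_{AB}$ to both $C$ and $D$, and gives $t_{AC}$ to $D$.

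The second construction uses the hashing method of~\cite{ABNP}. I
include a proof because both of the following bounds are needed.

\begin{lem}
\label{lem:near}
The piece has a classical scheme of size
$\min\{\binom bd,\binom{n-a}d\}\,2^{O(\sqrt n\log n)}$.
\end{lem}

\pf I start with the first bound. Let $T_j=\binom{b_j}{a_j}$ and
$\ell=2k+2$. Color the $a_j$-subsets of $B_j$ with $T_j$ colors so that
no $b_j$-subset contains $\ell$ of them with the same color. A random
coloring fails with probability at most
\begin{equation}
2^k\,T_j\binom{T_j}{\ell}T_j^{-\ell}\le\frac{4^k}{\ell!}<1,
\end{equation}
so such a coloring exists. Split by the colors of the sets $x\cap B_j$.
This makes at most $\prod_jT_j\le\binom bd$ pieces.

Each $y$ now contains fewer than $\ell$ subsets of $B_j$ with the right
size and color. Read them as integers below $2^k$. The product of their
pairwise differences is less than $2^{k\ell^2}$, so one of the first
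$k\ell^2$ primes does not divide it. Let $p_j(y)$ be the least such
prime. Split by the primes $p_j(y)$, and then by the residues of $x\cap
B_j$ modulo $p_j$. The primes are polynomial in $n$, so this multiplies
the number of pieces by $n^{O(k)}$.

Let $(\X,\Y)$ be one of the resulting pieces, and let ${\cal A}_j=\{x\cap
B_j:x\in\X\}$. Each $y\in\Y$ contains at most one member of ${\cal
A}_j$. Take the classical selector scheme for the indicator function of
$\X$, and give $W$ to everyone. For each $j$ and each $u\in{\cal A}_j$,
give the members of $u$ fresh random strings whose sum is
$(m_{i,u_i})_{i\in B_j}$. If $u$ is empty, give those messages to
everyone. The size is $2^{O(\sqrt n\log n)}$.

A set $x\in\X$ obtains the view at $x$, and so recovers $s$. A set
$y\in\Y$ obtains the messages for at most one $u$ in each block, and
otherwise only independent random strings. If it obtains messages in
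every block, it has the view at a set $v\subseteq y$, and $v\notin\X$.
If it misses block $j$, it has part of the view at some $v$ with $|v\cap
B_j|\ne a_j$, and again $v\notin\X$. Either way it learns nothing.

For the second bound, exchange the roles of $x$ and $y$ in the
splitting. Color the $b_j$-subsets of $B_j$ with
$\binom{|B_j|-a_j}{b_j-a_j}$ colors, so that no $a_j$-subset lies in
$\ell$ of them with the same color. Split by the colors of $y$, then by
primes chosen for $x$, and then by the residues of $y$. This makes at
most $\binom{n-a}dn^{O(k)}$ pieces. In each piece, every $x\cap B_j$
lies in at most one member of ${\cal B}_j=\{y\cap B_j:y\in\Y\}$.

Take the classical selector scheme for the function which is $0$ exactly
on $\Y$, and give $W$ to everyone. For $i\in B_j$, write $m_{i,c}$ as a
sum of random strings, one for each $u\in{\cal B}_j$ with $u_i\ne c$.
Give the string for $u$ to every member of $B_j\setminus u$. If there is
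no such $u$, give $m_{i,c}$ to everyone. The size is again $2^{O(\sqrt
n\log n)}$.

For each $i$, a set $y\in\Y$ lacks one summand of $m_{i,1-y_i}$. So it
has at most the view at $y$, and learns nothing. Given $x\in\X$, let $v$
agree on $B_j$ with the member of ${\cal B}_j$ containing $x\cap B_j$ if
there is one, and with $x$ otherwise. Then $x$ holds every summand of
every $m_{i,v_i}$. Since $v\supseteq x$, we have $v\notin\Y$, and $x$
recovers $s$. \qed

\noindent{\bf Proof of Theorem~\ref{thm:general}:} If $\delta\ge0.1585$,
use lemma~\ref{lem:far}. Since $h((1-\delta)/2)\le1-\delta^2/(2\ln2)$,
the exponent is at most
\begin{equation}
\frac12\left(1-\frac{0.1585^2}{2\ln2}\right)<0.49094 .
\end{equation}
If $\delta<0.1585$, use lemma~\ref{lem:near}. The number
$M=\min\{b,n-a\}$ is at most $(n+d)/2\le0.57925n$. We have $\log\binom
Md\le Mh(d/M)$, and the right side increases with $M$, and with $d$
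while $d\le M/2$. So the exponent is at most
\begin{equation}
0.57925\;h\!\left(\frac{0.1585}{0.57925}\right)
<0.57925\times0.8467<0.4905 .
\end{equation}
Adding up the $2^{o(n)}$ pieces gives a classical scheme of size
$2^{0.49094n+o(n)}$. Theorem~\ref{thm:convert} gives the same bound for
a qubit. \qed

\section{Construction of a Typical Access Structure}
\label{sec:typical}

\begin{thm}
\label{thm:typical}
There is a constant $c$ such that almost all access structures have
$C(\Gamma)\le n^c$, and almost all quantum access structures have
$Q(\Gamma)\le n^c$.
\end{thm}

Together with theorem~\ref{thm:stabilizer}, this says that for almost
every quantum access structure, the best scheme is exponentially smaller
than the best stabilizer scheme.

As in~\cite{BF}, the reason is that a typical access structure changes
from unauthorized to authorized over a few sizes of sets. Define the
{\em gap} of $\Gamma$ as the size of its largest unauthorized set minus
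the size of its smallest authorized set, or $0$ if this is negative.
Theorem~\ref{thm:typical} follows at once from the next two theorems.

\begin{thm}
\label{thm:gap}
If $\Gamma$ has gap $D$, then $C(\Gamma)\le n^{D+O(1)}$. If it is a
quantum access structure, then also $Q(\Gamma)\le n^{D+O(1)}$.
\end{thm}

The proof uses theorem~\ref{thm:selector} below, which gives every
function a perfect selector scheme of polynomial size with a quantum
register $W$.

\medskip
\pf By theorem~\ref{thm:convert}, it is enough to bound $C(\Gamma)$.
Split the task for $\Gamma$ by $a=|x|$ and $b=|y|$. If $a>b$, use
Shamir's scheme. Otherwise let $d=b-a\le D$, and take the following
subtasks of the piece $(\X,\Y)$.

For each set $z$ of size $d$, take
\begin{equation}
\{x:x\cap z=\emptyset\},\qquad\{y:z\subseteq y\}.
\label{eq:slice}
\end{equation}
For each set $u$ with $1\le|u|\le d$, take $\binom d{|u|}$ copies of
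\begin{equation}
\{x:u\subseteq x\},\qquad\{y:y\cap u=\emptyset\}.
\label{eq:easy}
\end{equation}
Consider a pair with $|x\setminus y|=e$, so that $|y\setminus x|=d+e$.
It is covered $\binom{d+e}d$ times by (\ref{eq:slice}). By Vandermonde's
identity, the number of times it is covered by (\ref{eq:easy}) is
\begin{equation}
\sum_{j\ge1}\binom dj\binom ej=\binom{d+e}d-1 .
\end{equation}
The total is odd, so lemma~\ref{lem:odd} applies. There are fewer than
$\binom nd+\binom{n+d}d=O(n^d)$ subtasks, and it remains to solve each
with polynomial size.

For (\ref{eq:easy}), give the secret to one member of $u$.

For (\ref{eq:slice}), I use the reduction of~\cite{LVW} for sets of a
single size. Take a selector scheme for the indicator function of $\X$.
For $i\notin z$, give $m_{i,1}$ to party $i$. For every $i$, share
$m_{i,0}$ by Shamir's scheme with threshold $a$ among the parties
outside $z\cup\{i\}$. Since $W$ cannot be copied, run all of this $n$
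times independently with the same secret, giving $W$ to party $j$ in the
$j$th run.

A set $x$ of the subtask has $m_{i,1}$ for $i\in x$, and has $a$ shares
of $m_{i,0}$ for $i\notin x$. It holds $W$ in at least one run, so it
has the view at $x$ and recovers $s$.

For a set $y$ of the subtask, put $v=y\setminus z$. Then $|v|=a$ and
$v\notin\X$. The set $y$ has $m_{i,1}$ only for $i\in v$, and for those
$i$ it has just $a-1$ shares of $m_{i,0}$. So in every run it has at
most the view at $v$, together with independent random strings. It
learns nothing. \qed

\begin{thm}
\label{thm:narrow}
Almost all access structures, and almost all quantum access structures,
have gap at most $10$.
\end{thm}

\pf Call a family which is closed under supersets an {\em up-set}.
Korshunov~\cite{Korshunov} proved that almost every up-set on $[n]$
contains no set of size at most $n/2-3$ and contains every set of size
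at least $n/2+3$. (This is a weak form of his result; see
also~\cite{BF}.) That gives the first statement. Quantum access
structures are a vanishing fraction of all up-sets, so they need a
further argument.

For up-sets ${\cal A}\subseteq{\cal B}$, let $U({\cal A},{\cal B})$ be
the uniform distribution on the up-sets lying between them. These form a
distributive lattice. By the FKG inequality~\cite{FKG}, any two
increasing events are then nonnegatively correlated. Enlarging ${\cal
A}$ conditions on an increasing event, and shrinking ${\cal B}$
conditions on a decreasing one. Hence the probability of an increasing
event under $U({\cal A},{\cal B})$ is nondecreasing in both ${\cal A}$
and ${\cal B}$.

Let $\Gamma$ be a uniformly random up-set with no two disjoint members.
(The empty family is one of these, and can be neglected.) Having no two
disjoint members is a decreasing event, and containing a set of size at
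most $n/2-3$ is an increasing one. By FKG and Korshunov's theorem,
$\Gamma$ contains such a set with probability $o(1)$.

Put $t=\lceil n/2\rceil+3$, and let ${\cal L}$ be the family of subsets
of $[n]$ of size at least $t$. Condition on the members of $\Gamma$ of
size less than $t$, and suppose all of them have size more than $n/2-3$.
Every member of ${\cal L}$ meets all of these, and meets every other
member of ${\cal L}$. So $\Gamma\cap{\cal L}$ has distribution $U({\cal
A},{\cal L})$ for some ${\cal A}$. Let $E$ be the increasing event that
every subset of $[n]$ of size at least $t+5$ is present. Its conditional
probability is at least its probability $q$ under $U(\emptyset,{\cal
L})$.

To bound $q$, take a uniformly random up-set $\Gamma'$ on $[2t+4]$, and
let $\Gamma''$ consist of its members which lie inside $[n]$. By
Korshunov's theorem, with probability $1-o(1)$ we have
$\Gamma''\subseteq{\cal L}$ and $\Gamma''$ satisfies $E$. Now condition
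on $\Gamma''\subseteq{\cal L}$ and on the family
$\Gamma'\setminus\Gamma''$. A set not inside $[n]$ has no superset
inside $[n]$, so this forces no set into $\Gamma''$. Thus $\Gamma''$ has
distribution $U(\emptyset,{\cal B})$ for some ${\cal B}\subseteq{\cal
L}$, and satisfies $E$ with probability at most $q$. It follows that
$q=1-o(1)$.

So with probability $1-o(1)$, every authorized set of $\Gamma$ has size
more than $n/2-3$, and every unauthorized set has size at most $t+4\le
n/2+15/2$. \qed

\section{Sharing Classical Secrets}
\label{sec:classical}

It remains to build the selector schemes used in the last section.

\begin{thm}
\label{thm:selector}
Every function $g:\{0,1\}^n\to\{0,1\}$ has a perfect selector scheme of
size $n^{O(1)}$, with $W$ a quantum register.
\end{thm}

The proof passes through imperfect schemes. The {\em error} of a
selector scheme is the largest probability of reading $s$ wrongly from a
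view with $g(v)=1$. Its {\em leakage} is the largest trace distance
$\frac12\|\rho_{v,0}-\rho_{v,1}\|_1$ with $g(v)=0$, where $\rho_{v,s}$
is the view at $v$ for secret $s$. I first make both quantities
exponentially small. I then show how to cancel a small leakage exactly,
and how to exchange error with leakage.

The signed cycles, the use of polynomial interpolation, and the hiding
of one special round among many in the first step are all from the
two-party protocol in~\cite{May}. May also mentions a posting which
suggests that the two-party protocol can be made perfect. I have not
seen it, and claim no priority for that case.

\begin{lem}
\label{lem:cycle}
Every $g$ has a selector scheme of size $n^{O(1)}$ whose error and
leakage are at most $2^{-2n-2}$.
\end{lem}

\pf Let $\mathbb F$ be a field whose order is the least power of 2 that
is at least $n+2$. List its nonzero elements as $\lambda_j$, for
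$j\in\mathbb Z_M$, where $M=|\mathbb F|-1$. Let $G$ be the multilinear
polynomial over $\mathbb F$ which equals $1-g$ on $\{0,1\}^n$. A
polynomial in one variable of degree at most $|\mathbb F|-2$ sums to
zero over $\mathbb F$. Since the characteristic is 2, this gives
\begin{equation}
\sum_jG(v+\lambda_j\alpha)=G(v)
\label{eq:line}
\end{equation}
for all $v,\alpha\in\mathbb F^n$. Fix an $\mathbb F_2$-linear map
$\phi:\mathbb F\to\mathbb F_2$ with $\phi(1)=1$, and put
$\chi(z)=(-1)^{\phi(G(z))}$.

The scheme consists of independent {\em rounds}, each of which is either
{\em ordinary} or {\em special}. In a round, the dealer picks
$j\in\mathbb Z_M$ and $z\in\mathbb F^n$ at random and sets
\begin{equation}
m_{i,c}=(z_i-c)/\lambda_j .
\end{equation}
The register $W$ has dimension $M$. Its state is $|j\rangle$ in a
special round, and $(|j\rangle-\chi(z)|j+1\rangle)/\sqrt2$ in an
ordinary round.

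The messages in the view at $v$ form the vector
$\alpha=(z-v)/\lambda_j$, which is uniform and independent of $j$. Given
$\alpha$, the state of $W$ in a special round is therefore $I/M$. In an
ordinary round it is
\begin{equation}
\rho_\alpha=\frac1M\left(I-\frac{V+V^\dagger}2\right),
\end{equation}
where $V$ is the unitary
\begin{equation}
V=\sum_j\chi(v+\lambda_j\alpha)\,|j+1\rangle\langle j| .
\end{equation}
By (\ref{eq:line}), the product of the signs in $V$ is $(-1)^{1-g(v)}$.

If $g(v)=1$, then $V$ has an eigenvector with eigenvalue $1$, which can
be computed from $v$ and $\alpha$. A test for this vector never succeeds
in an ordinary round. It succeeds with probability $1/M$ in a special
round.

If $g(v)=0$, then $V^M=-I$. So every eigenvalue of $V$ has real part at
most $\cos(\pi/M)\le1-\eta$, where $\eta=2/M^2$. Hence
$\rho_\alpha\ge\eta I/M$, and $\rho_\alpha$ is a mixture of $I/M$, with
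weight $\eta$, and some other state. The view can thus be simulated from
a single classical signal. The signal is ``blank'' in every special
round, and is ``blank'' with probability $\eta$ in an ordinary round.

To send a bit $e$, use two batches of $N$ rounds, numbered $0$ and $1$.
Make one random round of batch $e$ special, and all the others ordinary.
When $g(v)=1$, the tests reveal $e$ with probability $1/M$, and never
give a wrong value.

When $g(v)=0$, let $S$ be the set of blank rounds in a batch. The
probability of $S$ with a special round present is $|S|/(N\eta)$ times
its probability without one. Without one, $|S|$ is binomial with mean
$N\eta$ and variance at most $N\eta$. So the two distributions are at
distance at most $1/(2\sqrt{N\eta})$. The signals for $e=0$ and $e=1$
are then at distance at most $\theta=1/\sqrt{N\eta}$. Two such
distributions have a common part of weight $1-\theta$. The view can
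therefore be simulated by someone who is told $e$ with probability
$\theta$, and is otherwise told nothing.

Finally, let $K=16(n+1)$. Split $s$ by Shamir's scheme into $K$ shares
of $q=\lceil\log(K+1)\rceil$ bits, with threshold $K/2$. Send every bit
of every share $r=\lceil M\ln(4q)\rceil$ times, with $N=\lceil
16q^2r^2/\eta\rceil$. If $g(v)=1$, each share is read in full with
probability at least $1-qe^{-r/M}\ge3/4$. If $g(v)=0$, the simulator is
told anything about a given share with probability at most
$qr\theta\le1/4$. These events are independent between shares, and their
probabilities do not depend on $s$. By Hoeffding's inequality, the error
and leakage are at most $e^{-K/8}\le2^{-2n-2}$. There are $2KqrN$
rounds, each of size $O(n\log n)$. \qed

To cancel the leakage, the dealer will pick one input at random and show
it a decoy which leaks in the opposite direction. The holder of the view
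must not be able to tell whether it was picked. For this I use a
standard kind of private computation~\cite{FKN}.

\medskip
\noindent{\bf Claim:} {\sl Given $y\in\{0,1\}^n$ and strings $K_0,K_1$
of length $\ell$, there are a classical public string and messages
$m_{i,c}$, of total size $O(n^2(\ell+\log n))$, with the following
property. The view at $v$ determines $K_1$ if $v=y$ and $K_0$ otherwise.
For each $v$, its distribution depends on $y,K_0,K_1$ only through that
string.}
\medskip

\noindent{\bf Proof of Claim:} Choose random $r_1,\ldots,r_n\in\mathbb
Z_{n+1}$, and random tables $U_0,\ldots,U_n$ from $\mathbb Z_{n+1}$ to
$\ell$-bit strings. Let $T(t)=K_1$ when $t=\sum_ir_i$, and $T(t)=K_0$
otherwise. The message $m_{i,c}$ consists of a shift $\mu_{i,c}$, equal
to $r_i$ if $c=y_i$ and to $r_i+1$ if not, together with the table
\begin{equation}
t\mapsto U_{i-1}(t)\oplus U_i(t+\mu_{i,c}).
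\end{equation}
The public string consists of $U_0(0)$ and the table $U_n\oplus T$.

Starting from $U_0(0)$, the holder of the view at $v$ computes one entry
of each $U_i$, and ends with $T(t^*)$, where $t^*=\sum_i\mu_{i,v_i}$.
This is $K_1$ exactly when $v$ and $y$ differ in no position. The shifts
in the view, the $n$ tables accompanying them, and $U_0$ are jointly
uniform. Given the shifts and those $n$ tables, $U_n(t)$ is $U_0(t-t^*)$
plus a known string. So the public entries with $t\ne t^*$ are uniform
and independent of the rest of the view, and the remaining entry is
fixed by $T(t^*)$. \qed

\begin{lem}
\label{lem:cancel}
A selector scheme for $g$ of size $S$ and leakage at most $2^{-n}$ can
be turned into one with leakage $0$, no greater error, and size
polynomial in $n$ and $S$.
\end{lem}

\pf Let $Z$ be the number of inputs with $g(v)=0$; we may assume
$Z\ge1$. For each such $v$, write
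\begin{equation}
(Z-1)(\rho_{v,0}-\rho_{v,1})=\Delta_+-\Delta_-,
\end{equation}
with $\Delta_\pm\ge0$ supported on orthogonal subspaces. They have the
same trace $\beta\le(Z-1)2^{-n}\le1$. Define the decoy states
\begin{align}
\tau_{v,0}&=\Delta_-+(1-\beta)\rho_{v,0},\\
\tau_{v,1}&=\Delta_++(1-\beta)\rho_{v,0}.
\end{align}
They are classical on the message registers, because the $\rho_{v,s}$
are, and they satisfy
\begin{equation}
(Z-1)\rho_{v,0}+\tau_{v,0}=(Z-1)\rho_{v,1}+\tau_{v,1}.
\label{eq:cancel}
\end{equation}

The dealer picks $y$ uniformly with $g(y)=0$, and prepares two copies of
all the registers. The first is a run of the given scheme. In the
second, $W$ and the messages $m_{i,y_i}$ are in the state $\tau_{y,s}$,
and the other messages are zero. Each copy is encrypted with its own
one-time pad, using random Pauli operators on $W$ and random strings on
the messages. The copies are placed in two slots in random order.

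Let $K_0$ be the slot number and pad of the first copy, and $K_1$ those
of the second. Apply the claim to $y,K_0,K_1$. The new register $W$
holds both encrypted versions of $W$ and the public string of the claim.
The new message with index $(i,c)$ holds both encrypted messages and the
claim's message with that index.

The view at $v$ reveals one slot number and one pad, and these are
uniformly random whether or not $v=y$. The other slot is maximally
mixed. So the view is a fixed reversible channel applied to $\rho_{v,s}$
when $v\ne y$, and the same channel applied to $\tau_{v,s}$ when $v=y$.
If $g(v)=1$, only the first case occurs, and the error is unchanged. If
$g(v)=0$, the second case has probability $1/Z$, and by
(\ref{eq:cancel}) the view does not depend on $s$. \qed

The last step is a purification argument, like those
in~\cite{Got,ABMSV}.

\begin{lem}
\label{lem:exchange}
If $1-g$ has a selector scheme of size $S$ with leakage $0$ and error
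$\epsilon$, then $g$ has one of size $O(S)$ with error $0$ and leakage
at most $2\sqrt\epsilon$.
\end{lem}

\pf Let $|\Psi_0\rangle$ and $|\Psi_1\rangle$ purify the two encodings
of the given scheme, using an extra register $F$ of $S$ qubits. With one
more qubit $E$, encode $s$ as
\begin{equation}
\frac1{\sqrt2}\bigl(|0\rangle_E|\Psi_0\rangle
+(-1)^s|1\rangle_E|\Psi_1\rangle\bigr).
\end{equation}
Discard the old register $W$ and let $EF$ take its place. As the message
with index $(i,c)$, use the old register with index $(i,1-c)$. The new
view at $v$ then consists of everything outside the old view $P$ at $v$.

If $g(v)=1$, then $|\Psi_0\rangle$ and $|\Psi_1\rangle$ agree on $P$. So
a unitary acting outside $P$ takes $|\Psi_1\rangle$ to $|\Psi_0\rangle$.
Applying it when $E$ is $|1\rangle$ leaves $E$ in the state
$(|0\rangle+(-1)^s|1\rangle)/\sqrt2$, which reveals $s$ with certainty.

If $g(v)=0$, the trace distance between the two new views is
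$\|\Tr_P|\Psi_0\rangle\langle\Psi_1|\,\|_1$. By Uhlmann's
theorem~\cite{Uhlmann}, this is the fidelity
$\|\sqrt{\rho_{v,0}}\sqrt{\rho_{v,1}}\|_1$ of the two old views.
Fidelity cannot decrease under the measurement which reads the old
secret with error $\epsilon$, so it is at most $2\sqrt\epsilon$.

The new messages are quantum. To make them classical, encrypt each with
its own random Pauli operator, move the result into $W$, and use the key
as the message. This adds only independent keys and maximally mixed
registers to each view. \qed

\noindent{\bf Proof of Theorem~\ref{thm:selector}:} Apply
lemma~\ref{lem:cycle} to $1-g$. Lemma~\ref{lem:cancel} removes the
leakage, leaving error at most $2^{-2n-2}$. Lemma~\ref{lem:exchange}
then gives a scheme for $g$ with error $0$ and leakage at most $2^{-n}$.
A second use of lemma~\ref{lem:cancel} makes this scheme perfect. Each
of the three transformations keeps the size polynomial. \qed

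\end{document}
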